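\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,tikz,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{re}[thm]{Remark}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fm}{{\mathfrak m}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\red}{red}

\begin{document}

\title{On curves without solvable points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over any ground field, the generic curve of genus $g \geq 10$ has no
point over a solvable extension of its field of definition. Together with
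results of P\'al, this decides for every $g$ other than $1,5,7,9$ whether
all curves of genus $g$ have a solvable point. More precisely, we show
that the Galois group of each closed point of the generic curve has the
symmetric group of degree $\lfloor g/2 \rfloor$ as a subquotient. The
proof follows the conjugates of such a point along paths in the moduli
space of tropical curves. A small Galois group would force them to be
distributed according to a system of linear equations that has no
non-negative solution.
\end{abstract}

\maketitle

\section{Definitions and results}

\subsection*{Solvable points}
Unless it is called stable, a {\em curve} over a field $K$ is smooth,
projective and geometrically connected. Let $P$ be a closed point of
a curve, and let $P(\overline{K})$ be the finite set of geometric
points above it. The {\em Galois group} $\Gal(P)$ is the image of
$\Aut(\overline{K}/K)$ in the permutation group of $P(\overline{K})$,
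and $P$ is called {\em solvable} if this group is solvable. We allow the
residue field of $P$ to be inseparable over $K$. So a curve without
solvable points has no point over any solvable Galois extension of $K$,
and no point whose coordinates can be expressed in radicals.

A {\em subquotient} of a group is a quotient of one of its subgroups. We
write $S_n$ and $A_n$ for the symmetric and alternating groups of
degree $n$.

\subsection*{The generic curve}
Let $k$ be a field and let $g \geq 3$. The moduli space of genus-$g$
curves over $k$ is geometrically irreducible \cite{DM69}; let $K_g$
be its function field. The curves without non-trivial automorphisms form
a dense open subset, over which there is a universal family. The generic
fibre $C_g$ of that family is a curve over $K_g$, the {\em generic curve}
of genus $g$.

\subsection*{Stable graphs}
A {\em stable graph} is a finite connected graph $\Gamma=(V,E)$,
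possibly with loops and multiple edges, in which each vertex $u$ has a
genus $g(u) \geq 0$ such that $2g(u)-2+\val(u)>0$. Its {\em genus} is
\[ |E|-|V|+1+\sum_{u \in V} g(u). \]
These are the dual graphs of stable curves: vertices are irreducible
components and edges are nodes. Automorphisms of $\Gamma$ must respect
the genera of the vertices. To {\em contract} a set of edges is to
replace each connected component of the subgraph that they span by one
vertex, whose genus is the genus of that component.

\subsection*{Main results}
For which $g$ does every curve of genus $g$, over every field, have
a solvable point? P\'al \cite{Pal04} proved that this holds for
$g=0,2,3,4$. He also constructed counterexamples for all $g \geq 40$
and for a list of smaller genera that begins with $6,8,10,11,15,16$. Our
first theorem closes all gaps from genus $10$ onwards.

\begin{thm} \label{thm:solvable}
For every field $k$ and every $g \geq 10$, the generic curve $C_g$
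has no solvable point.
\end{thm}

We are not aware of any earlier example in, for instance, genus
$12,13,14,17$ or $18$. Theorem~\ref{thm:solvable} follows from the case
$n=5$ of a quantitative statement.

\begin{thm} \label{thm:subquotient}
Let $k$ be any field, let $n \geq 3$ and let $g \geq 2n$. Then $S_n$
is a subquotient of $\Gal(P)$ for every closed point $P$ of $C_g$.
\end{thm}

This determines, up to a factor of about four, the degree of the
equations that one has to solve in order to find a point on a curve.

\begin{cor} \label{cor:tower}
Let $g \geq 10$, and let $K_g=F_0 \subseteq F_1 \subseteq \cdots
\subseteq F_j$ be a tower of finite extensions such that $C_g(F_j) \neq
\emptyset$. Then $[F_i:F_{i-1}] \geq \lfloor g/2 \rfloor$ for some $i$.
\end{cor}

In the other direction, an effective canonical divisor provides a point
over a single extension of degree at most $2g-2$. The strong form of
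Franchetta's conjecture, which is a theorem in all characteristics
\cite{Schroer03}, implies that the product of the degrees in the tower
is divisible by $2g-2$. That does not exclude solvable towers.

P\'al's counterexamples are defined over complete discretely valued
fields. In them, the Galois group of the residue field acts on the dual
graph of the special fibre, and it induces a non-solvable group on every
orbit of vertices or edges. A solvable point then has nowhere to reduce
to. Since all orbits must be large, only certain genera arise in this
manner. We use P\'al's observation in Proposition~\ref{prop:symmetry},
but we apply it to graphs that {\em do} have fixed vertices. Any amount of
genus can be placed on these vertices, and a solvable point is free to
reduce to them. The obstruction appears only when several degenerations
are compared. We connect them by paths of monomial valuations, which
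are paths in the moduli space of tropical curves in its guise as a
skeleton, due to Abramovich, Caporaso and Payne \cite{ACP15}. Along
these paths we specialise divisors from curves to graphs, as in Baker's
work \cite{Baker08}.

\begin{re}
Our results say nothing about number fields, whose decomposition
groups are all solvable. Over $\mathbb{Q}$, \c{C}iperiani and Wiles
\cite{CW08} found solvable points on genus-one curves that have points
everywhere locally and a semistable Jacobian, and Rawson \cite{Rawson24}
relates solvable points in genus at least $5$ to the Bombieri--Lang
conjecture. For varieties of higher dimension see \cite{Wooley16}.
\end{re}

In Section~\ref{sec:Mass} we attach to a closed point of the
generic curve a {\em mass function} on each stable graph with
edge lengths, and we express it through piecewise linear functions.
Section~\ref{sec:Symmetry} shows that a sufficiently symmetric set
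of edges carries no mass, and that no mass can cross it when the lengths
vary. In Section~\ref{sec:Bipartite} we apply this to complete bipartite
graphs and deduce the main results.

We do not settle P\'al's question for $g=1,5,7,9$; these are now the
only remaining cases. Remark~\ref{re:limits} shows where our argument
stops.

\section{The mass function} \label{sec:Mass}

\subsection*{The universal stable curve}
Let $H$ be the Hilbert scheme of tricanonically embedded stable curves of
genus $g$ over $\overline{k}$, and let $\cC \to H$ be its universal
family. We need two standard facts.

\begin{enumerate}
\item[(H1)] The scheme $H$ is smooth and irreducible, and the generic
fibre of $\cC$ is smooth. Let $\xi \in H$ and let $R$ be the completion of
a strict henselisation of $\cO_{H,\xi}$. At each node $e$ of the closed
fibre of $\cC_R$, the completed local ring of $\cC_R$ is isomorphic to
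\[ R[[x,y]]/(xy-t_e), \]
where $t_e \in R$ is unique up to a unit. The elements $t_e$ form part of
a regular system of parameters of $R$. In particular, $\cC$ is regular.

\item[(H2)] Let $\Gamma=(V,E)$ be a stable graph of genus $g$. The
points of $H$ whose geometric fibre has dual graph isomorphic to $\Gamma$
form an irreducible, locally closed stratum of codimension $|E|$. Let
$\eta_\Gamma$ be its generic point, with residue field $\kappa$. Then
$\Gal(\kappa^{\mathrm{sep}}/\kappa)$ acts on the dual graph of the
geometric fibre over $\eta_\Gamma$ through the full group $\Aut(\Gamma)$.
\end{enumerate}

For (H1) see \cite{DM69}. Statement (H2) is the description of the
boundary strata in \cite[Section 3]{ACP15}, pulled back to $H$. Indeed,
the choices of an isomorphism between the dual graph and $\Gamma$ form
an \'etale $\Aut(\Gamma)$-torsor over the stratum. Its total space
is also a $\mathrm{PGL}_{5g-5}$-torsor over the irreducible stack
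$\prod_{u \in V} \mathcal{M}_{g(u),\val(u)}$, and is therefore
irreducible.

From now on, $K$ is the function field of $H$ and $C$ is the generic
fibre of $\cC$. We fix a closed point $P$ of $C$, and we write $N>0$ for
its degree over $K$.

\subsection*{Monomial valuations}
Let $\Gamma=(V,E)$ be a stable graph of genus $g$ without loops. Let $R$
be the ring in (H1) for $\xi=\eta_\Gamma$, and identify the dual graph
of the closed fibre of $\cC_R$ with $\Gamma$. Since $\dim R=|E|$, we have
\[ R \cong \kappa^{\mathrm{sep}}[[\,t_e \mid e \in E\,]]. \]
Let $F$ be the fraction field of $R$, which contains $K$, and let $\Omega$
be an algebraic closure of $F$.

A vector $\ell \in \RR_{\geq 0}^E$ of edge lengths defines a valuation
$v_\ell$ on $F$, given on $R$ by
\[ v_\ell\Big(\sum_\alpha c_\alpha t^\alpha\Big):=
\min\{\alpha \cdot \ell \mid c_\alpha \neq 0\}. \]
The elements of $R$ of valuation at least $\lambda$ form the ideal
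generated by the monomials $t^\alpha$ with $\alpha \cdot \ell \geq
\lambda$. Hence $v_\ell$ depends only on $\ell$ and the ideals $(t_e)$.
Its centre on $\Spec R$ is the prime ideal $\fp_\ell$ generated by the
$t_e$ with $\ell_e>0$.

Over $R/\fp_\ell$, the nodes $e$ with $\ell_e>0$ extend to sections,
and all other nodes are smoothed. So the geometric fibre of $\cC_R$ over
$\fp_\ell$ has as its dual graph the graph $\Gamma_\ell$ obtained from
$\Gamma$ by contracting the edges of length zero. This identification
is canonical: nodes and components are labelled by their specialisations
in the closed fibre.

\begin{de}
Let $w$ be an extension of $v_\ell$ to $\Omega$. Each point $Q \in
C(\Omega)$ extends over the valuation ring of $w$, and so reduces to
a point of the geometric fibre over $\fp_\ell$. If that point is a
node, then $\red(Q)$ is the corresponding edge of $\Gamma_\ell$.
Otherwise, $\red(Q)$ is the vertex of $\Gamma_\ell$ whose component
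contains it. The {\em mass} $m_\ell(\sigma)$ of a vertex or edge $\sigma$
of $\Gamma_\ell$ is the number of points $Q \in P(\Omega)$ with
$\red(Q)=\sigma$, each counted with its multiplicity in the divisor
$P_\Omega$.
\end{de}

Masses are non-negative integers, and they add up to $N$. They do not
depend on $w$, because all extensions of $v_\ell$ to $\Omega$ are
conjugate over $F$. The next lemma allows us to compare masses that come
from different graphs.

\begin{lm} \label{lm:contraction}
For non-zero $\ell \in \{0,1\}^E$, the isomorphism class of the pair
$(\Gamma_\ell,m_\ell)$ depends only on the isomorphism class of
$\Gamma_\ell$, and not on $\Gamma$ or $\ell$.
\end{lm}

\begin{proof}
The points in $P(\Omega)$ are defined over the algebraic closure of $K$
in $\Omega$, and all extensions of a valuation of $K$ to that field
are conjugate. So the pair is determined, up to isomorphism, by the
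restriction of $v_\ell$ to $K$. We show that this restriction is the
order of vanishing at $\eta_{\Gamma_\ell}$.

Write $\fp:=\fp_\ell$, let $b$ be the number of edges of $\Gamma_\ell$,
and let $\xi$ be the image of $\fp$ in $H$. Since $\xi$ lies in the
stratum of $\Gamma_\ell$, we have $\dim \cO_{H,\xi} \geq b=\dim R_\fp$.
The local homomorphism $\cO_{H,\xi} \to R_\fp$ is flat, and its fibres are
regular because $H$ is excellent. It follows that $\dim \cO_{H,\xi}=b$,
so that $\xi=\eta_{\Gamma_\ell}$, and that $R_\fp/\fm_\xi R_\fp$ is a
field. Thus $\fm_\xi R_\fp=\fp R_\fp$, and faithful flatness gives
\[ \cO_{H,\xi} \cap \fp^i R_\fp=\fm_\xi^i \quad
\text{for all } i \geq 0. \]
As $v_\ell$ is the $\fp$-adic order on $R_\fp$, this proves the claim.
\end{proof}

\subsection*{Masses and slopes}
Let $\cD$ be the closure of $P$ in $\cC$. Since $\cC$ is regular, $\cD$ is
a Cartier divisor. For $u \in V$, let $d(u)$ be the degree of the line
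bundle $\cO(\cD)$ on the component $u$ of the closed fibre of $\cC_R$.
The divisor $\cD$ may contain components of that fibre, so $d(u)$ need
not be the mass of $u$. We now compute the difference.

Let $e$ be an edge at $u$. Choose the coordinates in (H1) such that,
in the closed fibre, the branch $y=0$ lies on the component $u$. A local
equation of $\cD$ at the node is non-zero in $R[[x,y]]/(xy-t_e)$, by
flatness, and it has a unique expansion
\[ f=\sum_{i \geq 0} a_i x^i + \sum_{j \geq 1} b_j y^j
\qquad \text{with } a_i,b_j \in R. \]
For $\ell \in \RR_{\geq 0}^E$ and $0 \leq \rho \leq \ell_e$ define
\[ \varphi_{u,e}(\ell,\rho):=\min\Big\{
\min_{i \geq 0}\big(v_\ell(a_i)+i\rho\big),\
\min_{j \geq 1}\big(v_\ell(b_j)+j(\ell_e-\rho)\big)\Big\}. \]
This is the least weight of a monomial $t^\alpha x^i$ or $t^\alpha y^j$
occurring in $f$. All variables have non-negative weight, so within each
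of the two families only the monomials that are minimal for divisibility
matter, and by Dickson's lemma these are finite in number. Hence
$\varphi_{u,e}$ is the minimum of finitely many linear forms in
$(\ell,\rho)$ with integer coefficients. In particular, it is continuous
on its entire domain, including the places where some lengths vanish.

If $\ell_e>0$, then we write $s_\ell(u,e)$ for the right derivative of
$\rho \mapsto \varphi_{u,e}(\ell,\rho)$ at $0$. This is an integer.

\begin{prop} \label{prop:slopes}
Let $\ell \in \RR_{\geq 0}^E$ and let $u \in V$.
\begin{enumerate}
\item If $e$ is an edge at $u$ with $\ell_e>0$ and $m_\ell(e)=0$, then
\[ s_\ell(u,e)=
\frac{\varphi_{u,e}(\ell,\ell_e)-\varphi_{u,e}(\ell,0)}{\ell_e}. \]
\item If all edges at $u$ have positive length, so that $u$ is also a
vertex of $\Gamma_\ell$, then
\[ m_\ell(u)=d(u)-\sum_{e \text{ at } u} s_\ell(u,e). \]
\end{enumerate}
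\end{prop}

\begin{proof}
We may replace $(\Omega,w)$ by its completion, which is again
algebraically closed.

For (1), let $Z \cong \Spec R/(t_e)$ be the component of the non-smooth
locus of $\cC_R \to \Spec R$ that passes through the node $e$. Its
infinitesimal neighbourhoods are local and finite over $R$, hence
complete. So the formal completion of $\cC_R$ along $Z$ is given by the
ring $R[[x,y]]/(xy-t_e)$ with the $(x,y)$-adic topology. The points of
$C(\Omega)$ that reduce to $e$ are those that reduce into $Z$, and they
therefore form the open annulus $0<w(x)<\ell_e$.

After the substitution $y=t_e/x$, the local equation $f$ becomes a
convergent Laurent series on this annulus, and $\varphi_{u,e}(\ell,\rho)$
is the least valuation of its terms at $w(x)=\rho$. By the theory of
Newton polygons, the number of zeros of $f$ on the annulus is the total
decrease in slope of the concave function $\varphi_{u,e}(\ell,\cdot)$
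on $(0,\ell_e)$. This number is $m_\ell(e)$. If it is zero, then the
function is affine, and (1) follows.

For (2), let $Y$ be the component corresponding to $u$ of the special
fibre over the valuation ring of $w$. Over $R/\fp_\ell$, the component
$u$ of the closed fibre extends to a smooth proper family with geometric
generic fibre $Y$. Hence $\cO(\cD)$ has degree $d(u)$ on $Y$.

We use the slope formula \cite[Theorem 5.15]{BPR13}. It says that a
non-zero rational function $f$ on $C_\Omega$ has a scalar multiple that
reduces to a non-zero rational function on $Y$, and that the order of this
reduction at a point of $Y$ is the outgoing slope of the valuation of $f$
in the direction of that point. Apply this to the local equations of
$\cD$. We find that a scalar multiple of the canonical section of
$\cO(\cD)$ reduces to a non-zero rational section $\tau$ of
$\cO(\cD)|_Y$, whose order at the node $e$ is $s_\ell(u,e)$. At a point of
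$Y$ that is not a node, the local equation is analytic on the residue
disc, so the order of $\tau$ is the number of its zeros in that disc.
These latter orders add up to $m_\ell(u)$, and all orders together add up
to $d(u)$.
\end{proof}

\section{Symmetric degenerations} \label{sec:Symmetry}

We keep the notation of the previous section, and we fix a subgroup
$\Sigma$ of $\Aut(\Gamma)$. If $\ell$ is $\Sigma$-invariant, then $\Sigma$
also acts on $\Gamma_\ell$. The following is P\'al's obstruction
\cite{Pal04}, in the form in which we need it.

\begin{prop} \label{prop:symmetry}
Let $\ell \in \RR_{\geq 0}^E$ be $\Sigma$-invariant. Then $m_\ell$ is
$\Sigma$-invariant. Moreover, if $\sigma$ is a vertex or edge of
$\Gamma_\ell$ with $m_\ell(\sigma)>0$, then the permutation group induced
by $\Sigma$ on the orbit of $\sigma$ is a subquotient of $\Gal(P)$.
\end{prop}

\begin{proof}
The group $\Gal(\kappa^{\mathrm{sep}}/\kappa)$ acts on the strict
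henselisation of $\cO_{H,\eta_\Gamma}$, and hence on $R$, $F$ and $\cC_R$.
It fixes $K$ pointwise, and it permutes the ideals $(t_e)$ in the same
way as it permutes the nodes. An element whose image in $\Aut(\Gamma)$
lies in $\Sigma$ therefore preserves $v_\ell$. Since all extensions of
$v_\ell$ to $\Omega$ are conjugate over $F$, such an element extends to
an automorphism of $\Omega$ that preserves $w$. Let $\Delta$ be the group
of all automorphisms of $\Omega$ obtained in this manner. By (H2), the
homomorphism $\Delta \to \Sigma$ is surjective.

Because $\Delta$ fixes $K$, it preserves the divisor $P_\Omega$, and it
acts on $P(\Omega)$ through a subgroup $\overline{\Delta}$ of $\Gal(P)$.
Because it preserves $w$, the map $\red$ is $\Delta$-equivariant. This
proves that $m_\ell$ is invariant. If $m_\ell(\sigma)>0$, then the orbit
of $\sigma$ is contained in $\red(P(\Omega))$. An element of $\Delta$ that
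acts trivially on $P(\Omega)$ then acts trivially on this orbit. So the
group induced on the orbit is a quotient of $\overline{\Delta}$.
\end{proof}

\begin{ex}
Let $\Gamma$ be the complete graph on five vertices with $\Sigma=A_5$,
or the incidence graph of the Fano plane with
$\Sigma=\mathrm{GL}_3(\mathbb{F}_2)$. Give all vertices genus $0$ and all
edges length $1$. In both cases $\Sigma$ acts faithfully on every orbit,
and some orbit must have positive mass. So $\Gal(P)$ is not solvable.
This recovers the genera $6$ and $8$ from P\'al's list.
\end{ex}

If $\Sigma$ has fixed vertices, then Proposition~\ref{prop:symmetry}
gives no information on how the mass is divided among them. The next
statement shows that this division is nevertheless rigid. It is essential
that the edges away from $u$ are allowed to shrink to length zero.

\begin{prop} \label{prop:constant}
Let $u \in V$. Assume that, for each edge $e$ at $u$, the permutation
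group induced by $\Sigma$ on the orbit of $e$ is not a subquotient of
$\Gal(P)$. Then $m_\ell(u)$ takes the same value for all
$\Sigma$-invariant $\ell \in \RR_{\geq 0}^E$ that are positive on the
edges at $u$.
\end{prop}

\begin{proof}
These vectors $\ell$ form a convex set $U$. Let $e$ be an edge at $u$. By
Proposition~\ref{prop:symmetry}, we have $m_\ell(e)=0$ for all $\ell \in
U$. Proposition~\ref{prop:slopes}(1) now shows that $\ell \mapsto
s_\ell(u,e)$ is continuous on $U$. It takes integer values, so it is
constant. By Proposition~\ref{prop:slopes}(2), so is $\ell \mapsto
m_\ell(u)$.
\end{proof}

\section{Relations from complete bipartite graphs} \label{sec:Bipartite}

\subsection*{Two families of graphs}
Fix $n$ with $3 \leq n \leq g+1$ and set $h:=g-n+1$. For $0 \leq a \leq
h$, let $B_a$ be the stable graph of genus $g$ that consists of two
vertices, of genera $a$ and $h-a$, joined by $n$ edges. Give all edges
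length $1$, and define
\[ \mu(a):=\text{the mass of the vertex of genus $a$ in $B_a$.} \]
If $a=h-a$, then an automorphism interchanges the two vertices, and they
have the same mass by Proposition~\ref{prop:symmetry}. So $\mu(a)$ is a
well-defined non-negative integer in all cases.

Next let $q \geq 2$ and $c,a_1,\ldots,a_q \geq 0$ be integers with
$2c+q \geq 3$. Let $\Gamma(c;a_1,\ldots,a_q)$ be the complete bipartite
graph with vertices $u_1,\ldots,u_q$ of genera $a_1,\ldots,a_q$ on one
side, and vertices $z_1,\ldots,z_n$, all of genus $c$, on the other. This
graph is stable, and it has genus $g$ if and only if
\begin{equation} \label{eq:genus}
(q-1)(n-1)+nc+a_1+\cdots+a_q=g.
\end{equation}
For $n=5$, the picture shows $B_a$, $\Gamma(0;a_1,a_2,a_3)$ and
$\Gamma(1;a_1,a_2)$. Unlabelled vertices have genus $0$ if they are
black and genus $1$ if they are white.
\begin{center}
\begin{tikzpicture}[scale=.55,
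  blk/.style={circle,fill,inner sep=1.4pt},
  wht/.style={circle,draw,fill=white,inner sep=1.6pt}]
\node[blk,label=left:{$a$}] (p) at (0,0) {};
\node[blk,label=right:{$h-a$}] (pp) at (3,0) {};
\foreach \ang in {-70,-35,0,35,70}
  {\draw (p) to[bend left=\ang] (pp);}
\node[blk,label=above:{$a_1$}] (u1) at (7.5,1) {};
\node[blk,label=above:{$a_2$}] (u2) at (9,1) {};
\node[blk,label=above:{$a_3$}] (u3) at (10.5,1) {};
\foreach \x in {7,8,9,10,11}
  {\node[blk] (z) at (\x,-1) {};
   \draw (z)--(u1) (z)--(u2) (z)--(u3);}
\node[blk,label=above:{$a_1$}] (w1) at (15,1) {};
\node[blk,label=above:{$a_2$}] (w2) at (17,1) {};
\foreach \x in {14,15,16,17,18}
  {\node[wht] (z) at (\x,-1) {};
   \draw (z)--(w1) (z)--(w2);}
\end{tikzpicture}
\end{center}

\begin{prop} \label{prop:relation}
Assume that $S_n$ is not a subquotient of $\Gal(P)$. Then for all
$q,c,a_1,\ldots,a_q$ as above that satisfy~\eqref{eq:genus} we have
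\[ \mu(a_1)+\cdots+\mu(a_q)=N. \]
\end{prop}

\begin{proof}
Let $\Gamma:=\Gamma(c;a_1,\ldots,a_q)$, and let $\Sigma:=S_n$ act by
permuting the $z_j$ and fixing the $u_i$. The $z_j$ form an orbit, and for
each $i$ so do the $n$ edges at $u_i$. On each of these orbits the induced
group is $S_n$. Let $\mathbf{1}$ be the vector in which all lengths are
$1$. By Proposition~\ref{prop:symmetry}, the function $m_{\mathbf{1}}$
vanishes on all edges and on all $z_j$. Hence
\[ m_{\mathbf{1}}(u_1)+\cdots+m_{\mathbf{1}}(u_q)=N. \]

Now fix $i$, and let $\ell$ be equal to $1$ on the edges at $u_i$ and to
$0$ on all other edges. Both $\mathbf{1}$ and $\ell$ are
$\Sigma$-invariant and positive on the edges at $u_i$, so
Proposition~\ref{prop:constant} gives $m_{\mathbf{1}}(u_i)=m_\ell(u_i)$.
Since $q \geq 2$, the edges of length zero span a connected subgraph that
contains all vertices except $u_i$. Therefore $\Gamma_\ell$ is isomorphic
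to $B_{a_i}$, and $m_\ell(u_i)=\mu(a_i)$ by Lemma~\ref{lm:contraction}.
\end{proof}

\subsection*{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:subquotient}]
The map from the smooth-fibre locus of $H$ to the moduli space of curves
is dominant. It makes $K$ an extension of $K_g$, and $C$ is the base
change of $C_g$. Given a closed point $P_0$ of $C_g$, choose a closed
point $P$ of $C$ above it. Then $\Gal(P)$ is a subquotient of
$\Gal(P_0)$. So it suffices to show that $S_n$ is a subquotient of
$\Gal(P)$.

Suppose that it is not, and set $r:=g-2n+2 \geq 2$. We apply
Proposition~\ref{prop:relation} with $(q,c)=(3,0)$ and with $(q,c)=(2,1)$,
and obtain
\begin{align}
\mu(a_1)+\mu(a_2)+\mu(a_3)&=N
&&\text{whenever } a_1+a_2+a_3=r, \label{eq:three}\\
\mu(a_1)+\mu(a_2)&=N
&&\text{whenever } a_1+a_2=r-1. \label{eq:two}
\end{align}
For $1 \leq a \leq r$, compare~\eqref{eq:three} for the triple $(0,a,r-a)$
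with~\eqref{eq:two} for the pair $(a-1,r-a)$. This gives
$\mu(a)=\mu(a-1)-\mu(0)$, and hence
\[ \mu(a)=(1-a)\,\mu(0) \quad \text{for } a=0,\ldots,r. \]
As $r \geq 2$, we have in particular $\mu(2)=-\mu(0)$. Masses are
non-negative, so $\mu(0)=0$, and then $\mu(a)=0$ for all $a \leq r$.
Now~\eqref{eq:three} says that $N=0$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solvable}]
By Theorem~\ref{thm:subquotient} with $n=5$, the Galois group of each
closed point of $C_g$ has the non-solvable subquotient $S_5$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tower}]
Set $n:=\lfloor g/2 \rfloor \geq 5$, and suppose that all steps in the
tower have degree less than $n$. Let $G$ be the permutation group induced
by $\Aut(\overline{K_g}/K_g)$ on the $K_g$-embeddings of $F_j$ into
$\overline{K_g}$. It preserves the nested partitions given by restricting
embeddings to the fields $F_i$. So $G$ is contained in an iterated wreath
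product of symmetric groups of degree less than $n$.

A point in $C_g(F_j)$ lies above a closed point whose Galois group is a
quotient of $G$. By Theorem~\ref{thm:subquotient}, the simple group $A_n$
is therefore a subquotient of the wreath product. A simple subquotient of
a group extension is a subquotient of the kernel or of the quotient.
Applying this repeatedly, we find that $A_n$ is a subquotient of
$S_{n-1}$. This contradicts $n!/2>(n-1)!$.
\end{proof}

\begin{re} \label{re:limits}
The proof needs the inequality $g \geq 2n$. For $g=2n-1$, the only
relations that Proposition~\ref{prop:relation} provides are
$2\mu(0)+\mu(1)=N$ and $2\mu(0)=N$, and they have the non-negative
solution $\mu(0)=N/2$, $\mu(1)=0$. For $n=5$ this is the case of genus
$9$. In genus $5$ and $7$, equation~\eqref{eq:genus} has no admissible
solution with $n \geq 5$ at all.
\end{re}

\end{document}
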